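# Perverse schobers and singular Soergel bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapranov and Schechtman predicted that the categories attached to the parabolic subgroups of a Weyl group $W$ fit together into a perverse schober on $W\backslash\mathfrak h$. A precise form of this prediction was established in type $A$ by Dyckerhoff and Wedrich. We treat all finite Coxeter groups.

In the first part we show that complexes of singular Soergel bimodules satisfy categorical versions of the axioms which classify perverse sheaves on $W\backslash\mathfrak h$. The main step is the construction of invertible Rickard complexes in every type. We prove the same axioms for constructible sheaves on partial flag varieties.

In the second part we construct a $W$-equivariant schober on $\mathfrak h$ itself, out of Soergel bimodules twisted by elements of $W$. Its local sections are the complexes of bimodules induced from singular ones.

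## 0. Introduction

**A. Goals of the paper.** Let $W$ be a finite Coxeter group and $\mathfrak h$ its complexified reflection representation. The braid group of $W$ acts on the homotopy category of Soergel bimodules [Ro]. If $W$ is the Weyl group of a reductive group $G$, the braid group also acts on the constructible derived category of the flag variety. Either action is a local system of categories on the open stratum of $W\backslash\mathfrak h$.

Kapranov and Schechtman [KS1] proposed that the second local system extends across the discriminant to a *perverse schober*, that is, a categorical perverse sheaf. The data on the smaller strata should come from the partial flag varieties $G/P$. The algebraic counterparts of these varieties are the singular Soergel bimodules of Williamson [Wi], which exist for every $W$. Our goal is to prove the prediction in both settings and in all types.

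There is no general definition of a perverse schober. A statement of this kind is made precise by choosing a description of perverse sheaves by linear algebra and lifting its axioms to categories. Two such descriptions apply here.

1. Perverse sheaves on $W\backslash\mathfrak h$ are described by *mixed Bruhat sheaves* [KS3]. We lift their axioms by replacing sums with filtrations, and call the result a *Bruhat schober* (Definition 1.4).
2. Perverse sheaves on $\mathfrak h$, smooth along the Coxeter arrangement $\mathcal H$, are described by hyperbolic stalks [KS2]. The corresponding categorical notion is the *$\mathcal H$-schober* of [BKS].

We construct a schober of each kind.

**B. Summary of the results.**

**Theorem A.** *For every finite Coxeter group, the bounded homotopy categories of singular Soergel bimodules form a Bruhat schober. For every connected complex reductive group $G$, so do the constructible derived categories of the varieties $G/P$.*

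A schober must give a local system on every stratum, so we need equivalences between singular categories. They are attached to pairs of faces of $\mathcal H$ with the same linear span.

**Theorem B.** *Each such pair determines an invertible complex of singular Soergel bimodules. For every flat $L$ of $\mathcal H$, these complexes satisfy the relations of the fundamental groupoid of the open stratum of $L_{\mathbb C}$.*

**Theorem C.** *For every finite Coxeter group there is a $W$-equivariant $\mathcal H$-schober with the following properties. Its chamber categories are the homotopy category of Soergel bimodules, and the functors between them are given by Rouquier complexes. Its sections near a face are the complexes whose terms are induced from singular Soergel bimodules of that face.*

**C. Relation to earlier work.** The closest result is that of Dyckerhoff and Wedrich [DW], who define schobers on symmetric powers of $\mathbb C$ and construct one from singular Soergel bimodules of type $A$. Their axioms are $\infty$-categorical and use Beck–Chevalley cubes particular to the symmetric groups. Ours are stated for triangulated categories and make sense for any $W$. We do not compare the two sets of axioms in type $A$.

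The combinatorics of §1 comes from [KS3]. That paper uses Bruhat orbits and the Tits product to build a perverse sheaf from functions on flag varieties over a finite field, and anticipates a categorical version. Our §3 carries this out. Intertwining functors between flag varieties are of course classical.

That Rouquier complexes behave as resolutions of standard bimodules is due to Libedinsky and Williamson [LW]. One-sided singular versions were studied by Patimo [Pa]. In type $A$, invertible complexes between singular categories go back to Rickard and to Chuang and Rouquier [CR]; see [CK] and [HRW] for their braid relations. Our proof of Theorem B uses neither $\mathfrak{sl}_2$-actions nor geometry, so it includes $H_3$, $H_4$ and the dihedral groups.

The gluing of chamber categories in §4 is reminiscent of Kazhdan and Laumon [KL]. Soergel bimodules twisted by group elements also occur in [GT].

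**D. Organization of the paper.** In §1 we define Bruhat schobers and reduce their construction to three properties of a system of functors indexed by pairs of faces. In §2 we verify these properties for Soergel bimodules and prove Theorem B. In §3 we verify them for flag varieties, which completes the proof of Theorem A. Theorem C is proved in §4.

## 1. Faces and Bruhat schobers

**A. Reminder on the Coxeter arrangement.** Let $(W,S)$ be a finite Coxeter system, $V$ its real reflection representation, and $\mathfrak h=V\otimes\mathbb C$. The reflection hyperplanes form an arrangement $\mathcal H$ which divides $V$ into *faces*. Open faces are called *chambers*, and $C_+$ is the dominant one. We write $A\le B$ if $A\subset\overline B$.

The stabilizer $W^A$ of a face $A$ is generated by the reflections in the hyperplanes containing $A$. The *type* of $A$ is the subset $I\subset S$ such that $A$ is conjugate to the face of $C_+$ with stabilizer $W_I$. For each $K\supset I$ there is exactly one face $\le A$ of type $K$.

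A face is determined by its signs $+,0,-$ with respect to the hyperplanes. When one hyperplane is fixed, we denote the signs of $A,B,C',\dots$ by $a,b,c',\dots$. The *Tits product* $AB$ is the face with sign $a$ if $a\ne0$ and sign $b$ if $a=0$. It is associative, and

$$A\le AB,\qquad W^{AB}=W^A\cap W^B,\qquad B\le B'\ \Rightarrow\ AB\le AB'.$$

**Definition 1.1.** A face $B$ is *between* $A$ and $C$ if $b\in\{a,c\}$ for every hyperplane. The triple $(A,B,C)$ is *admissible* if, in addition, $W^B\subset W^A$ or $W^B\subset W^C$.

Both notions are unchanged when the triple is reversed. If $B$ is between $A$ and $C$, then $W^A\cap W^C\subset W^B$. For three chambers, admissibility means that $B$ lies on a minimal gallery from $A$ to $C$.

**Lemma 1.2.** *The following triples are admissible.*

*(a) $(A,B,C)$ with $A\ge B\ge C$.*

*(b) $(A,BA,B)$ for any $A,B$.*

*(c) $(C_2D,\,C_1D,\,CD)$ with $C_2\le C_1\le C$.*

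*(d) $(A,B,B')$, $(A,A',B')$, $(A',A,B)$ and $(A',B',B)$, where $W^A=W^B$, $A'\ge A$ is a chamber, and $B'=BA'$.*

*Proof:* (a) If $b\neq0$ then $b=a$, and if $b=0$ then $c=0$. Part (b) follows from the definition of the product.

(c) If $c_1\ne0$, the second and third signs agree. If $c_1=0$, then $c_2=0$ and the first and second signs agree. Moreover $W^{C_1D}\subset W^{C_2D}$.

(d) Either $a=b=0$ and $a'=b'$, or else $a=a'\ne0$ and $b=b'\neq0$. This gives betweenness in all four cases. The middle stabilizer is either trivial or equal to $W^A=W^B$. ∎

**B. Reminder on mixed Bruhat sheaves.** Let $\Xi$ be the set of $W$-orbits of pairs of faces, and write $[C,D]$ for the orbit of $(C,D)$. The pairs of types $I,J$ give a subset $\Xi(I,J)=W_I\backslash W/W_J$. There are two partial orders on $\Xi$:

$$[C,D]\ge'[C_1,D]\ \text{ for } C\ge C_1,\qquad [C,D]\ge''[C,D_1]\ \text{ for } D\ge D_1 .$$

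Such an inequality is *anodyne* if the two pairs have the same stabilizer. For $m'\ge' n'\le'' n$ put

$$\operatorname{Sup}(m',n)=\{m\in\Xi\ :\ m'\le''m\ge'n\}.$$

A *mixed Bruhat sheaf* consists of finite-dimensional vector spaces $E(m)$, $m\in\Xi$, with maps

$$\partial'_{m,n}:E(m)\to E(n)\quad(m\ge'n),\qquad \partial''_{m,n}:E(n)\to E(m)\quad(m\ge''n).$$

Each of the two families is required to be transitive, and anodyne inequalities must give isomorphisms. Finally, for $m'\ge'n'\le''n$ one requires

$$\partial''_{n,n'}\,\partial'_{m',n'}=\sum_{m\in\operatorname{Sup}(m',n)}\partial'_{m,n}\,\partial''_{m,m'}.\tag{1.3}$$

The main theorem of [KS3], stated there for Weyl groups, identifies mixed Bruhat sheaves with perverse sheaves on $W\backslash\mathfrak h$ that are smooth along the natural stratification.

**C. The categorical axioms.** Let $F$ be an exact functor between triangulated categories. A *filtration of $F$ with factors $G_1,\dots,G_r$* is a sequence of exact functors $0=F_0,F_1,\dots,F_r=F$ with natural transformations

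$$F_{i-1}\to F_i\to G_i\to F_{i-1}[1]$$

which give an exact triangle on every object.

**Definition 1.4.** A *Bruhat schober* consists of triangulated categories $\mathcal E(m)$, $m\in\Xi$, and exact functors $\partial'_{m,n}$, $\partial''_{m,n}$, directed as above, subject to the following conditions.

* (S1) The $\partial'$ form a 2-functor on $(\Xi,\ge')$. That is, they come with transitivity isomorphisms which are associative and unital. The same holds for the $\partial''$.
* (S2) For $m'\ge'n'\le''n$, the functor $\partial''_{n,n'}\partial'_{m',n'}$ has a filtration whose factors are the $\partial'_{m,n}\partial''_{m,m'}$, one for each $m\in\operatorname{Sup}(m',n)$.
* (S3) Anodyne inequalities give equivalences.

On Grothendieck groups these conditions become the axioms of a mixed Bruhat sheaf. In both our examples the filtration in (S2) comes from the filtration of a kernel by supports.

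**D. Radon systems.** It is more convenient to work with one category for each type. Given categories $\mathcal A_I$, $I\subset S$, we write $\mathcal A_A$ for $\mathcal A_I$ when $A$ has type $I$.

**Definition 1.5.** A *Radon system* consists of triangulated categories $\mathcal A_I$, exact functors $T(A,B):\mathcal A_B\to\mathcal A_A$ with $T(A,A)=\mathrm{Id}$, and isomorphisms

$$T(A,B)\,T(B,C)\xrightarrow{\ \sim\ }T(A,C)$$

for admissible triples. The functors and isomorphisms depend only on the $W$-orbit of the pair or triple, and satisfy the following conditions.

* (R1) The isomorphisms are unital. They are associative for every quadruple whose four subtriples are admissible.
* (R2) For $A'\ge A$, the functor $T(A',A)\,T(A,B)$ has a filtration with factors $T(gA',B)$, one for each $g\in (W^A\cap W^B)\backslash W^A/W^{A'}$.
* (R3) If $W^A=W^B$, then $T(A,B)$ is an equivalence.

The double cosets in (R2) label the orbits of pairs, with first face of the type of $A'$, which lie over $[A,B]$.

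**Proposition 1.6.** *A Radon system determines a Bruhat schober by the formulas*

$$\mathcal E[C,D]=\mathcal A_{CD},\qquad \partial'_{[C,D],[C_1,D]}=T(C_1D,\,CD),\qquad \partial''_{[C,D],[C,D_1]}=T(CD,\,CD_1).$$

*Proof:* The faces $C_1\le C$ and $D_1\le D$ are determined by their types, so the formulas do not depend on representatives. Axiom (S1) follows from (R1) and Lemma 1.2(a),(c). The stabilizer of $(C,D)$ is $W^{CD}$, so (S3) follows from (R3).

For (S2), choose representatives

$$m'=[C,D_1],\qquad n'=[C_1,D_1],\qquad n=[C_1,D],\qquad C\ge C_1,\quad D\ge D_1.$$

Put $A=C_1D_1$, $A'=C_1D$ and $B=CD_1$. Then $A'\geq A$, $W^B\subset W^A$, and

$$\partial''_{n,n'}\partial'_{m',n'}=T(A',A)\,T(A,B).$$

Each $m\in\operatorname{Sup}(m',n)$ has a representative $(C,D')$ with $D'\ge D_1$ and $(C_1,D')=g(C_1,D)$ for some $g\in W$. Such a $g$ fixes $C_1$. It also fixes $D_1$, the unique face of its type below both $D$ and $D'$. Hence $g\in W^A$. Conversely, each $g\in W^A$ gives an element $[C,gD]$ of $\operatorname{Sup}(m',n)$.

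The stabilizers of $C$ and $D$ in $W^A$ are $W^B$ and $W^{A'}$. It follows that $g\mapsto[C,gD]$ is a bijection

$$W^B\backslash W^A/W^{A'}\longrightarrow\operatorname{Sup}(m',n).$$

It remains to identify the factors in (R2). Let $D'=gD$ and $m=[C,D']$. Then $gA'=C_1D'$, and the Tits product of $B$ with $gA'$ is $CD_1C_1D'=CD'$. By Lemma 1.2(b),

$$T(gA',B)\simeq T(C_1D',\,CD')\,T(CD',\,CD_1)=\partial'_{m,n}\,\partial''_{m,m'}.\qquad∎$$

## 2. The Soergel schober

**A. Reminder on singular Soergel bimodules.** Let $R=\mathbb R[V]$, with linear forms in degree 2. All bimodules are graded and finitely generated, and morphisms have degree 0. The shift is $M\langle k\rangle^i=M^{i+k}$. Write $R^A$ and $R^I$ for the rings of invariants of $W^A$ and $W_I$. If $A$ has type $I$, the action of $W$ identifies $R^A$ with $R^I$ canonically.

For faces $A,B$ of types $I,J$, the *standard bimodule* is

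$$R(A,B)=R^{\,W^A\cap W^B}.$$

The rings $R^I=R^A$ and $R^J=R^B$ act on it by multiplication. Up to canonical isomorphism it depends only on $p=[A,B]$, and we also denote it by $R_p$.

Suppose $A$ and $B$ are comparable. Then tensoring with $R(A,B)$ is extension or restriction of scalars. The *singular Soergel bimodules* are the direct summands of finite sums of shifted tensor products of such $R(A,B)$. We denote the category of singular Soergel $(R^I,R^J)$-bimodules by $\mathcal S(I,J)$, and its bounded homotopy category by $\mathcal K(I,J)$. Both are Krull–Schmidt categories. The ordinary Soergel bimodules form $\mathcal S=\mathcal S(\emptyset,\emptyset)$.

For $I\subset K$, the extension $R^K\subset R^I$ is graded free and Frobenius. So extension and restriction of scalars are adjoint on both sides, up to a shift. Consequently every object of $\mathcal S(I,J)$ has left and right duals in $\mathcal S(J,I)$, and the same is true for $\mathcal K(I,J)$.

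Enumerate $\Xi(I,J)=\{p_1,p_2,\dots\}$ in increasing order, refining the Bruhat order. A *flag* on a bimodule $M$ is a finite increasing filtration whose $i$th factor is a sum of shifts of $R_{p_i}$. This is called a nabla flag in [Wi]. It is necessarily the filtration by supports, and its existence and graded multiplicities do not depend on the enumeration. Let $\ell(p)$ be the length of the longest element of the double coset $p$.

We use the following results of Williamson [Wi, §§4–7], which extend those of Soergel [So]. They apply because $V$ is reflection faithful.

**Theorem 2.1.** *(a) Up to shift, the indecomposable objects $B_p$ of $\mathcal S(I,J)$ are labelled by $p\in\Xi(I,J)$. Each $B_p$ has a flag in which $R_p$ occurs once and all other factors are shifts of $R_q$ with $q<p$.*

*(b) If $p\in\Xi(I,\emptyset)$ has longest element $x$, then $R\otimes_{R^I}B_p$ is a shift of $B_x$.*

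*(c) Let $P\in\mathcal S(I,J)$ and let $M$ have a flag. Then the Hilbert series of $\bigoplus_k\operatorname{Hom}(P,M\langle k\rangle)$ is a linear function of the graded multiplicities of the flag.*

*(d) Let $I'\subset I$ and $p\in\Xi(I,J)$. Then $R^{I'}\otimes_{R^I}R_p$ has a flag with factors $R_q\langle2\ell(q)-2\ell(p)\rangle$, one for each $q\in\Xi(I',J)$ lying over $p$.*

**B. Models of bimodules.** Call a bounded complex $Z$ of $(R^I,R^J)$-bimodules *negligible* if $\operatorname{Hom}(P,Z)$ is acyclic for all $P\in\mathcal S(I,J)$. Equivalently, $Z$ is right orthogonal to $\mathcal K(I,J)$ in the homotopy category of all bimodules.

**Definition 2.2.** A *model* of a bounded complex $M$ is a morphism $\widetilde M\to M$ with $\widetilde M\in\mathcal K(I,J)$ and with negligible cone.

A model represents the functor $\operatorname{Hom}(-,M)$ on $\mathcal K(I,J)$, so it is unique up to unique isomorphism. As with any semiorthogonal pair, the complexes which have models form a triangulated subcategory. On this subcategory $M\mapsto\widetilde M$ is an exact functor which kills negligible complexes.

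**Lemma 2.3.** *(a) A negligible complex stays negligible after tensoring, on either side, with a bounded complex of singular Soergel bimodules.*

*(b) If $Z\otimes_{R^J}R$ is negligible, then so is $Z$.*

*(c) If $M'$ is a step of a flag on $M$, then the complex $M'\to M\to M/M'$ is negligible.*

*(d) Every bimodule with a flag has a model.*

*Proof:* (a) For a single bimodule, use its dual to move it to the first argument of $\operatorname{Hom}$. The case of a complex follows by taking cones.

(b) By (a), the restriction of $Z\otimes_{R^J}R$ to $R^J$ is negligible. It contains $Z$ as a direct summand.

(c) All three terms have flags, and the multiplicities add. The functor $\operatorname{Hom}(P,-)$ is left exact. By Theorem 2.1(c) the dimensions add as well, so the resulting sequence is exact.

(d) By (c) it suffices to treat $R_p$. We use induction on $p$. By Theorem 2.1(a), a shift of $R_p$ is the top factor of the flag of $B_p$. The preceding step of this flag has a model by induction, and $B_p$ is its own model. Now apply (c). ∎

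We write $\widetilde R(A,B)$ for the model of $R(A,B)$. It equals $R(A,B)$ when $A$ and $B$ are comparable.

**Example 2.4.** For $s\in S$, Theorem 2.1(d) gives the flag

$$0\to R\langle-2\rangle\to R\otimes_{R^s}R\to R_s\to0.\tag{2.5}$$

So $\widetilde R_s=\{R\langle-2\rangle\to R\otimes_{R^s}R\}$. This is one of the two elementary Rouquier complexes, and it is invertible in $\mathcal K(\emptyset,\emptyset)$ by [Ro].

**C. Products and inverses.** If $W^A\cap W^C\subset W^B$, multiplication of polynomials gives a map

$$R(A,B)\otimes_{R^B}R(B,C)\to R(A,C).$$

These maps are associative. They hold more information than is visible on bimodules: for instance $R_s\otimes R_s=R$, whereas $\widetilde R_s\otimes\widetilde R_s$ is not a model of $R$.

**Theorem 2.6.** *(a) If $(A,B,C)$ is admissible, then multiplication makes $\widetilde R(A,B)\otimes\widetilde R(B,C)$ a model of $R(A,C)$.*

*(b) If $W^A=W^B$, then $\widetilde R(A,B)$ is invertible.*

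We call the complexes in (b) the *Rickard complexes* of $W$. The two parts are proved in §§D and E.

**D. Proof of Theorem 2.6(a).** Call a sequence of faces $(A_0,\dots,A_k)$ *good* if $W^{A_0}\cap W^{A_k}$ fixes every $A_i$ and the multiplication map

$$\widetilde R(A_0,A_1)\otimes\cdots\otimes\widetilde R(A_{k-1},A_k)\longrightarrow R(A_0,A_k)$$

is a model. Exchanging the left and right actions shows that the reverse of a good sequence is good. Uniqueness of models and associativity of multiplication give the following rule.

$(*)$ *If $(A_{i-1},A_i,A_{i+1})$ is good, then deleting $A_i$ does not affect whether the sequence is good.*

**Lemma 2.7.** *A triple $(A,B,C)$ is good in each of the following cases:*

*(i) $A\le B$ and $W^A\cap W^C\subset W^B$;*

*(ii) $A\ge B$ and $W^B\subset W^C$.*

*Proof of the lemma:* In case (i), $R(A,B)=R^B$ and $R(B,C)=R(A,C)$ as rings. In case (ii), $R(B,C)=R^B$ and $R(A,B)=R(A,C)=R^A$. So in both cases multiplication is an isomorphism of bimodules. Since $R(A,B)$ is a singular Soergel bimodule, Lemma 2.3(a) applies. ∎

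Let $(A,B,C)$ be admissible. After reversing it if necessary, we may assume $W^B\subset W^A$. In terms of signs, this gives

$$b\ne a\ \Longrightarrow\ b=c\ne0.\tag{2.8}$$

We prove that the triple is good in five steps of increasing generality.

*Step 1: $A,B,C$ are chambers.* The case $B=C$ is trivial. Suppose that $B$ and $C$ are adjacent. Then $[A,B]=x$, $[B,C]=s\in S$ and $[A,C]=xs>x$. Tensoring (2.5) with $R_x$ gives an exact sequence

$$0\to R_x\langle-2\rangle\to R_x\otimes_{R^s}R\to R_{xs}\to0 .$$

This is a flag because $x<xs$. By Lemma 2.3(c), the map $R_x\otimes\widetilde R_s\to R_{xs}$ has negligible cone. By Lemma 2.3(a), so does $\widetilde R_x\otimes\widetilde R_s\to R_x\otimes\widetilde R_s$. Hence the triple is good.

In general, use induction on the distance from $B$ to $C$. Let $C'$ be the next to last chamber on a minimal gallery from $B$ to $C$. The triples $(B,C',C)$ and $(A,C',C)$ are good by the adjacent case, and $(A,B,C')$ is good by induction. Apply $(*)$ in two ways to $(A,B,C',C)$.

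*Step 2: $B,C$ are chambers.* Put $A'=AB$, which is a chamber. The triples $(A,A',B)$ and $(A,A',C)$ are good by Lemma 2.7(i). If $b=a$ then $b=a'$, so $B$ is between $A'$ and $C$. Thus $(A',B,C)$ is good by Step 1. Apply $(*)$ to $(A,A',B,C)$.

*Step 3: $C$ is a chamber.* Put $B'=BC$. The triple $(B,B',C)$ is good by Lemma 2.7(i), and $(A,B,B')$ is good by the reverse of Lemma 2.7(ii). Since $b'\in\{b,c\}\subset\{a,c\}$, the triple $(A,B',C)$ is good by Step 2. Apply $(*)$ to $(A,B,B',C)$.

*Step 4: $W^C\subset W^B$.* Choose a chamber $C'\ge C$. By (2.8) the triple $(A,B,C')$ is admissible, so it is good by Step 3. The triple $(B,C,C')$ is good by the reverse of Lemma 2.7(ii). Hence $(A,B,C,C')$ is good.

As $W^C\subset W^A$, we have $R(A,C)\otimes_{R^C}R=R(A,C')$. So we have shown that the cone of

$$\widetilde R(A,B)\otimes\widetilde R(B,C)\to R(A,C)$$

becomes negligible after applying $-\otimes_{R^C}R$. It is therefore negligible, by Lemma 2.3(b).

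*Step 5: the general case.* Put $C'=CB$. Then $W^{C'}=W^C\cap W^B=W^C\cap W^A$. The triples $(B,C',C)$ and $(A,C',C)$ are good by the reverse of Lemma 2.7(i). By (2.8) the triple $(A,B,C')$ is admissible, so it is good by Step 4. Apply $(*)$ to $(A,B,C',C)$. ∎

**E. Proof of Theorem 2.6(b).** Let $I,J$ be the types of $A,B$, and choose chambers $A',B'$ as in Lemma 1.2(d). Put

$$X=\widetilde R(A,B),\qquad X'=\widetilde R(A',B').$$

By part (a), $X'$ is the product of the complexes $\widetilde R_s$ along a minimal gallery. So $X'$ is invertible.

Let $\mathsf I_I$ denote $R$ as an $(R,R^I)$-bimodule, and let $\mathsf P_I$ denote $R$ as an $(R^I,R)$-bimodule. Then $\mathsf P_I$ is right adjoint to $\mathsf I_I$. Omitting tensor signs, part (a) and Lemma 1.2(d) give

$$X\,\mathsf P_J\simeq\mathsf P_I\,X',\qquad \mathsf I_I\,X\simeq X'\,\mathsf I_J .$$

Let $X^\vee\in\mathcal K(J,I)$ be the right adjoint of $X$. Taking right adjoints in the second isomorphism, we get $X^\vee\,\mathsf P_I\simeq\mathsf P_J\,X'^{-1}$. Therefore

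$$X^\vee X\,\mathsf P_J\simeq X^\vee\,\mathsf P_I\,X'\simeq\mathsf P_J,\qquad X X^\vee\,\mathsf P_I\simeq X\,\mathsf P_J\,X'^{-1}\simeq\mathsf P_I .$$

It remains to cancel $\mathsf P$.

**Lemma 2.9.** *If $Y\in\mathcal K(J,J)$ and $Y\,\mathsf P_J\simeq\mathsf P_J$, then $Y\simeq R^J$.*

*Proof of the lemma:* The category $\mathcal K(J,J)$ is Krull–Schmidt, and the grading shift acts freely on the isomorphism classes of its indecomposable objects. So its split Grothendieck group is a free $\mathbb Z[v^{\pm1}]$-module, and an object is determined by its class there.

The bimodule $\mathsf P_J\mathsf I_J$ is a nonzero sum of shifts of $R^J$, with class $\pi\cdot[R^J]$, say. Multiplying the given isomorphism by $\mathsf I_J$ yields $\pi\cdot[Y]=\pi\cdot[R^J]$. Hence $[Y]=[R^J]$. ∎

Thus $X^\vee$ is inverse to $X$, and Theorem 2.6 is proved.

**F. The schober and its monodromy.** Let $\delta(A,B)$ be the number of hyperplanes with $b\neq0$ and $a\ne b$. It vanishes when $A\ge B$. Checking one hyperplane at a time, we find

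$$\delta(A,B)+\delta(B,C)=\delta(A,C)\qquad\text{if $B$ is between $A$ and $C$.}\tag{2.10}$$

The number $\ell([A,B])$ is the largest distance between a chamber $\ge A$ and a chamber $\ge B$. No hyperplane with $a=b\ne0$ separates two such chambers. All other hyperplanes separate $A(-B)C_+$ from $B(-A)(-C_+)$. Hence

$$\ell([A,B])=\delta(A,B)+\#\{H\in\mathcal H:\ B\subset H\}.\tag{2.11}$$

**Theorem 2.12.** *The categories $\mathcal A_I=\mathcal K(I,\emptyset)$ and the functors*

$$T(A,B)=\widetilde R(A,B)\langle2\delta(A,B)\rangle\otimes-$$

*form a Radon system. Hence they define a Bruhat schober.*

*Proof:* Theorem 2.6(a) and (2.10) give the required isomorphisms. An isomorphism of models is determined by the map to the bimodule which they model. So (R1) follows from the associativity of multiplication. Axiom (R3) is Theorem 2.6(b).

For (R2), let $p=[A,B]$. By Lemma 2.3(a), the kernel of $T(A',A)T(A,B)$ is a model of $R^{A'}\otimes_{R^A}R_p\langle2\delta(p)\rangle$. By Theorem 2.1(d) and (2.11), this bimodule has a flag with factors $R_q\langle2\delta(q)\rangle$, where $q$ runs over the orbits $[gA',B]$. By Lemma 2.3(c),(d), taking models turns the flag into a sequence of exact triangles of kernels. These give the required filtration of functors. ∎

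The Grothendieck groups of the $\mathcal A_I$ are free of finite rank over $\mathbb Z[v^{\pm1}]$. Over $\mathbb Q(v)$, the schober therefore decategorifies to a mixed Bruhat sheaf.

**Example 2.13.** Let $W=\{1,s\}$. The category at $[0,0]$ is $\mathcal K(\{s\},\emptyset)$, and the other four categories are $\mathcal K(\emptyset,\emptyset)$. The only nontrivial case of (S2) is the triangle

$$R\to R\otimes_{R^s}R\langle2\rangle\to\widetilde R_s\langle2\rangle .$$

Its first arrow is the unit of an adjunction between restriction and extension of scalars, and its last term is invertible. The other twist is a shift, because $R=R^s\oplus R^s\langle-2\rangle$. So we recover a spherical functor, which is the notion of a schober on the disk used in [KS1].

*Proof of Theorem B:* Let $L$ be a flat. The faces which span $L$ are the chambers of the arrangement induced on $L$, and they all have the same stabilizer. Their complexes $\widetilde R(A,B)$ are invertible by Theorem 2.6(b).

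By [De] and [Sa], the fundamental groupoid of the open stratum of $L_{\mathbb C}$ is generated by arrows between adjacent chambers. The relations say that minimal galleries with the same ends give the same arrow. If $B$ lies on a minimal gallery in $L$ from $A$ to $C$, then $(A,B,C)$ is admissible. So by Theorem 2.6(a), the product along any such gallery is isomorphic to $\widetilde R(A,C)$. ∎

**Example 2.14.** Let $W=H_3$ and let $L$ be a mirror. The induced arrangement consists of six lines in a plane. Theorem B gives a braid relation of length six between Rickard complexes. These complexes pass among the three categories $\mathcal K(\{s\},\emptyset)$, $s\in S$.

## 3. The schober of flag varieties

**A. Bruhat orbits as kernels.** Let $G$ be a connected complex reductive group with a fixed maximal torus and Weyl group $W$. A face $A$ determines the parabolic subgroup $P_A=L_AU_A$ whose roots are those nonnegative on $A$. The variety $F_A$ of conjugates of $P_A$ depends only on the type of $A$. We write $F$ for the full flag variety.

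Let $O(A,B)\subset F_A\times F_B$ be the $G$-orbit of $(P_A,P_B)$. By the Bruhat decomposition, $[A,B]\mapsto O(A,B)$ is a bijection from $\Xi(I,J)$ to the set of $G$-orbits. Let $\Delta(A,B)$ be the extension by zero of the constant sheaf $\mathbb Q$ on $O(A,B)$. We denote convolution by $*$.

**Theorem 3.1.** *The constructible derived categories $D^b_c(F_A)$ and the functors $T(A,B)=\Delta(A,B)*-$ form a Radon system. Hence they define a Bruhat schober.*

**B. Proof of Theorem 3.1.** We begin with the geometric meaning of admissibility.

**Lemma 3.2.** *For an admissible triple, the projection to $F_A\times F_C$ induces an isomorphism*

$$O(A,B)\times_{F_B}O(B,C)\xrightarrow{\ \sim\ }O(A,C).$$

*Proof of the lemma:* A root which is positive on $B$ is positive on $A$ or on $C$. The group $U_B$ is the product of its root subgroups taken in any order [Bo, 14.4]. Hence $U_B=(U_B\cap P_A)(U_B\cap P_C)$. Since $L_B$ lies in $P_A$ or in $P_C$, we obtain

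$$P_B=(P_B\cap P_A)(P_B\cap P_C).$$

This means that the fiber product is a single $G$-orbit, with stabilizer $P_A\cap P_B\cap P_C$.

The group $P_A\cap P_C$ is generated by the torus and the root subgroups it contains. A root which is nonnegative on $A$ and $C$ is nonnegative on $B$. So the stabilizer equals $P_A\cap P_C$. ∎

By proper base change, the lemma gives isomorphisms $\Delta(A,B)*\Delta(B,C)\simeq\Delta(A,C)$. For a quadruple as in (R1), both composite isomorphisms are induced by the projection of the triple fiber product to its outer factors. This proves (R1).

The kernel $\Delta(A',A)*\Delta(A,B)$ is the extension by zero of the constant sheaf on the preimage of $O(A,B)$ in $F_{A'}\times F_B$. This preimage is the union of the orbits $O(gA',B)$. Filtering it by open unions of orbits proves (R2).

For (R3), let $W^A=W^B$ and choose $A',B'$ as in Lemma 1.2(d). Put

$$X=\Delta(A,B),\quad X'=\Delta(A',B'),\quad \mathsf P_A=\Delta(A,A'),\quad \mathsf P_B=\Delta(B,B').$$

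Then $X*\mathsf P_B\simeq\mathsf P_A*X'$. Let $l$ be the distance between $A'$ and $B'$. Let $Y$ and $Y'$ be the derived $*$-extensions of $\mathbb Q[2l]$ from $O(B,A)$ and $O(B',A')$. It is classical that $Y'$ is inverse to $X'$; see [BBM, §2].

We claim that $Y*\mathsf P_A\simeq\mathsf P_B*Y'$. The left side is the pullback of $Y$ to $F_B\times F$, and the right side is the pushforward of $Y'$ to the same variety. By Lemmas 1.2(d) and 3.2, the preimage of $O(B,A)$ is $O(B,A')$, and $O(B',A')$ maps isomorphically onto $O(B,A')$. Using smooth base change, both sides are the derived $*$-extension of $\mathbb Q[2l]$ from $O(B,A')$.

It follows that

$$Y*X*\mathsf P_B\simeq\mathsf P_B,\qquad X*Y*\mathsf P_A\simeq\mathsf P_A .$$

The first isomorphism says that the pullback of $Y*X$ along the fibration $F_B\times F\to F_B\times F_B$ is the constant sheaf on the preimage of the diagonal. So $Y*X$ is a local system of rank one on the diagonal. It is trivial because $F_B$ is simply connected. The same argument applies to $X*Y$. This proves (R3). ∎

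Theorems 2.12 and 3.1 together give Theorem A.

## 4. Twisted Soergel bimodules and a schober on $\mathfrak h$

**A. Reminder on $\mathcal H$-schobers.** We recall the definition of [BKS, §3D], in the form where all categories are embedded in the one attached to the face $0$.

An *$\mathcal H$-schober* is a triangulated category $\mathcal E_0$ with full triangulated subcategories $\mathcal E_C$, one for each face, such that $\mathcal E_{C'}\subset\mathcal E_C$ for $C\le C'$. Each inclusion $\mathcal E_C\subset\mathcal E_0$ must have a right adjoint $g_C$. (As in the examples of [BKS], the inclusions play the role of pullbacks and the $g_C$ that of pushforwards.) Two conditions are imposed.

* (H1) If $C_2$ meets a segment joining a point of $C_1$ to a point of $C_3$, then the counit induces an isomorphism $g_{C_3}g_{C_2}\to g_{C_3}$ on $\mathcal E_{C_1}$.
* (H2) If $C$ and $C'$ have the same span and are adjacent in it, then $g_{C'}:\mathcal E_C\to\mathcal E_{C'}$ is an equivalence.

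By the *category of sections near $C$* we mean the intersection of the $\mathcal E_A$ over all chambers $A\ge C$. For a flop of relative dimension one, this intersection is identified in [BKS] with the category of perfect complexes on the contraction.

**B. The construction.** For a chamber $A=wC_+$, the bimodule $R(C_+,A)=R_w$ is invertible. Put

$$\mathcal S_A=\{R_w\otimes_RN\ :\ N\in\mathcal S\}.$$

For a face $C$, let $\mathcal S_C$ consist of the finite direct sums of objects of the $\mathcal S_A$, where $A\ge C$ is a chamber. Let $\mathcal E_C=K^b(\mathcal S_C)$, regarded as a full subcategory of $\mathcal E_0$ closed under isomorphisms. It is generated by the $\mathcal E_A$ with $A\ge C$. Twisting the left $R$-module structure by $w\in W$ defines an action of $W$ on $\mathcal E_0$ which takes $\mathcal E_C$ to $\mathcal E_{wC}$.

The following is the precise form of Theorem C.

**Theorem 4.1.** *(a) The categories $\mathcal E_C$ form a $W$-equivariant $\mathcal H$-schober. Condition (H2) holds for any two faces with the same span.*

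*(b) Identify each chamber category with $K^b(\mathcal S)$ by the twist above. Then $g_A:\mathcal E_B\to\mathcal E_A$ is the tensor product with the Rouquier complex $\widetilde R(A,B)$.*

*(c) Let $C\le C_+$ have type $I$. The sections near $C$ are the complexes homotopy equivalent to bounded complexes with terms $R\otimes_{R^I}N$, $N\in\mathcal S(I,\emptyset)$.*

**Example 4.2.** For $W=\{1,s\}$, the category $\mathcal S_0$ has three indecomposable objects up to shift: $R$, $R_s$ and $R\otimes_{R^s}R$. Each chamber category contains one of the first two, and both contain the third.

**C. Proof of Theorem 4.1(a),(b).** Let $A,B$ be chambers, and let $M=R(C_+,B)\otimes N$ with $N\in K^b(\mathcal S)$. Consider the morphism

$$R(C_+,A)\otimes\widetilde R(A,B)\otimes N\longrightarrow R(C_+,A)\otimes R(A,B)\otimes N=M .$$

Its source lies in $\mathcal E_A$. By Lemma 2.3(a), its cone is the twist by $R(C_+,A)$ of a negligible complex, so the cone lies in the right orthogonal $\mathcal E_A^\perp$.

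The $\mathcal E_B$ generate $\mathcal E_0$. Hence $g_A$ exists on all of $\mathcal E_0$, and on $\mathcal E_B$ it is given by the formula in (b). In particular $g_A:\mathcal E_B\to\mathcal E_A$ is an equivalence, by Theorem 2.6(b).

**Lemma 4.3.** *Let $A,B,D$ be chambers with $B$ between $A$ and $D$, and let $M\in\mathcal E_D$. Then the cone of $g_BM\to M$ lies in $\mathcal E_A^\perp$.*

*Proof of the lemma:* The composite $g_Ag_BM\to g_BM\to M$ is induced by the multiplication map $\widetilde R(A,B)\otimes\widetilde R(B,D)\to R(A,D)$. This map is a model by Theorem 2.6(a). Hence $g_Ag_BM\to g_AM$ is an isomorphism. ∎

The rest of the proof consists of three applications of this lemma.

*(I) Existence of the adjoints.* Let $C$ be a face, $B$ a chamber, and $M\in\mathcal E_B$. For every chamber $A\ge C$, the chamber $CB$ is between $A$ and $B$. So the cone of $g_{CB}M\to M$ lies in $\mathcal E_C^\perp$, while $g_{CB}M\in\mathcal E_C$. Therefore $g_C$ exists, and

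$$g_C|_{\mathcal E_B}=g_{CB}|_{\mathcal E_B}.\tag{4.4}$$

*(II) Condition* (H1). It suffices to take $M\in\mathcal E_B$ for a chamber $B\ge C_1$. We must show that the cone of $g_{C_2}M\to M$ lies in $\mathcal E_A^\perp$ for every chamber $A\ge C_3$. By (4.4) and the lemma, it is enough that $C_2B$ be between $A$ and $B$.

If $c_2=0$, the sign of $C_2B$ is $b$. If $c_2\ne0$, the sign is $c_2$. By collinearity it equals $c_1$ or $c_3$, and hence $b$ or $a$.

*(III) Condition* (H2). Let $C,C'$ have the same span, and put $g=g_{C'}$. Take $M\in\mathcal E_A$ and $N\in\mathcal E_B$, where $A,B\ge C$ are chambers. Under the adjunction, the map $\operatorname{Hom}(M,N)\to\operatorname{Hom}(gM,gN)$ becomes composition with the counit:

$$\operatorname{Hom}(M,N)\longrightarrow\operatorname{Hom}(gM,N).\tag{4.5}$$

By (4.4), $gM\in\mathcal E_{C'A}$. The chamber $A$ is between $C'A$ and $B$. Indeed, if $c\ne0$ then $a=b$. If $c=0$, then $c'=0$ and $C'A$ has sign $a$.

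So the cone of $g_AN\to N$ is right orthogonal to both $\mathcal E_A$ and $\mathcal E_{C'A}$. In (4.5) we may therefore replace $N$ by $g_AN\in\mathcal E_A$. The map is then bijective, because $g_{C'A}$ is fully faithful on $\mathcal E_A$.

Such objects $M,N$ generate $\mathcal E_C$, so $g$ is fully faithful on $\mathcal E_C$. Its image contains every $\mathcal E_{C'A}$ with $A\geq C$. Each chamber $A'\ge C'$ has the form $C'A$, with $A=CA'$. Thus $g$ is an equivalence. ∎

**D. Proof of Theorem 4.1(c).** Finitely generated graded bimodules form a Krull–Schmidt category. So a bounded complex is homotopy equivalent to a minimal one, unique up to isomorphism, whose terms are summands of the original terms. Each $\mathcal S_A$ is closed under summands. It follows that a complex is a section near $C$ if and only if the terms of its minimal complex lie in

$$\bigcap_{w\in W_I}R_w\otimes\mathcal S .$$

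The bimodules $R\otimes_{R^I}N$ lie in $\mathcal S$ and are isomorphic to their twists by $W_I$. So they belong to this intersection.

Conversely, let $B_x$ belong to the intersection. Suppose that $sx>x$ for some $s\in I$. Then $R_s\otimes B_x$ is an indecomposable Soergel bimodule. Its support involves $sx$, and otherwise only elements $sy$ with $y<x$, all of which are $<sx$. Hence it is a shift of $B_{sx}$.

By Theorem 2.1(b), $B_{sx}$ is induced from $R^s$, so $R_s\otimes B_{sx}\simeq B_{sx}$. Twisting by $s$ once more shows that $B_x$ is a shift of $B_{sx}$, which is impossible.

Therefore $x$ is the longest element of $W_Ix$. By Theorem 2.1(b), $B_x$ is induced from an object of $\mathcal S(I,\emptyset)$. This completes the proof of Theorem 4.1. ∎
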